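\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Finitely Many Gaps for the Skew-Shift]{Finitely Many Spectral Gaps for Skew-Shift Schr\"odinger Operators with Positive Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a skew-shift Schr\"odinger operator sampled by a nonconstant trigonometric polynomial of the quadratic phase has only finitely many spectral gaps in any compact interval on which the Lyapunov exponent is positive. This holds for almost every frequency, including all frequencies of bounded type. In particular, for the standard cosine model the spectrum is a finite union of intervals at every coupling $\lambda>1$. The same is true for an open and dense set of those analytic sampling functions on the two-torus whose exponent is positive at all energies.
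\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a one-dimensional ergodic Schr\"odinger operator reflects the dynamics that generates the potential. Irrational rotations produce Cantor sets. This is known for the almost Mathieu operator \cite{AJ}, and a recent preprint proves it for every nonconstant analytic sampling function wherever the Lyapunov exponent is positive \cite{GJY}. Bounded i.i.d.\ potentials produce finite unions of intervals, and finiteness of the number of gaps is one of the features expected of any sufficiently random deterministic potential \cite{DF2}.

The standard test case is the skew-shift $T(x,y)=(x+y,y+\omega)$ on $\T^2=(\R/\Z)^2$, with $\omega$ irrational. A continuous function $v:\T^2\to\R$ defines operators
\begin{equation}\label{eq:H}
[H_p\varphi]_n=\varphi_{n-1}+v(T^np)\varphi_n+\varphi_{n+1},
\qquad p\in\T^2,\ \varphi\in\ell^2(\Z),
\end{equation}
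which share a common spectrum $\Sigma_v$. A \emph{gap} is a bounded component of $\R\setminus\Sigma_v$, and $L_v(E)$ denotes the Lyapunov exponent. The main example is $v(x,y)=2\lambda\cos2\pi x$, with potential
\begin{equation}\label{eq:cos}
V_n=2\lambda\cos2\pi\Big(x+ny+\tbinom n2\omega\Big).
\end{equation}
It has long been conjectured that this model behaves like a random one: the exponent should be positive, the eigenfunctions localized, and the spectrum free of gaps. See \cite{B,BC,D,HLS}. Avila, Bochi, and Damanik showed that $\Sigma_v$ is nevertheless a Cantor set for generic continuous $v$, and asked whether this can happen for analytic $v$ \cite{ABD}.

We prove that the number of gaps is finite in the regime of positive exponent, with no largeness assumption on $v$. Let $a_1,a_2,\dots$ be the partial quotients of $\omega$. We assume throughout that, for some $\Theta$, there are infinitely many $k$ with
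\begin{equation}\label{eq:freq}
a_{k+i}\le \Theta i^2\quad\text{for all } i\ge1.
\end{equation}
This recurrent Diophantine condition, in the spirit of \cite{AK}, holds for almost every $\omega$ and for every $\omega$ of bounded type. For $\rho>0$, let $\CC_\rho$ be the Banach space of real functions on $\T^2$ that extend holomorphically to $|\im x|,|\im y|<\rho$ and continuously to the closure, with the supremum norm.

\begin{theorem}\label{t:main}
Let $v(x,y)=\sum_{|k|\le d}c_k(y)e^{2\pi ikx}$ be a real trigonometric polynomial such that $d\ge1$ and $c_d$ has no zero on $\T$. Let $I$ be a compact interval on which $L_v>0$. Then:
\begin{enumerate}
\item[{\rm(1)}] Only finitely many gaps of $\Sigma_v$ meet $I$.
\item[{\rm(2)}] For every $\rho>0$, the number of gaps of $\Sigma_{v'}$ that meet $I$ is bounded as $v'$ ranges over some neighborhood of $v$ in $\CC_\rho$.
\end{enumerate}
\end{theorem}

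Every nonconstant real trigonometric polynomial of $x$ alone is covered. Some dependence on $x$ is necessary, since $v=2\lambda\cos2\pi y$ gives the almost Mathieu operator.

The closest earlier result is due to Kr\"uger \cite{Kr}, who proved that the spectrum contains long intervals at sufficiently large coupling; see also \cite{Tao}. That result leaves the rest of the spectrum uncontrolled, so it does not bound the number of gaps at any coupling. Goldstein, Schlag, and Voda \cite{GSV} proved that the spectrum is an interval for multi-frequency shifts, at large coupling and under nondegeneracy assumptions. The proofs in \cite{GSV,Kr} construct spectrum by eliminating double resonances scale by scale. We argue differently: a gap makes the eigenvalue counting cocycle cohomologous to a constant, and we show that the resulting transfer functions form a precompact family. We do not show that the number of gaps is zero.

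\begin{coro}\label{c:main}
{\rm(1)} For every $\lambda>1$, the spectrum of the operator with potential \eqref{eq:cos} is a finite union of nondegenerate closed intervals.

{\rm(2)} The set $\mathcal P_\rho$ of all $v\in\CC_\rho$ with $L_v>0$ on $\R$ is open. For $v$ in an open dense subset of $\mathcal P_\rho$, the spectrum $\Sigma_v$ is a finite union of nondegenerate closed intervals.
\end{coro}

\begin{proof}
The set $\Sigma_v$ is compact and has no isolated points \cite{DF}, so it suffices to show that it has finitely many gaps. Part (1) follows from Theorem~\ref{t:main} and Herman's bound $L_v\ge\log\lambda$ \cite{He}. The set $\mathcal P_\rho$ is open by Proposition~\ref{p:upper} below and compactness, since $L_v>0$ off the spectrum. Trigonometric polynomials are dense in $\CC_\rho$, and adding $\delta\cos2\pi dx$, with $d$ larger than the degree and $\delta>0$ small, gives one to which Theorem~\ref{t:main}(2) applies.
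\end{proof}

For $0<\lambda\le1$, Theorem~\ref{t:main} reduces finiteness of the number of gaps to the conjectured positivity of the exponent, which we do not address.

Section~\ref{s:prelim} collects background on transfer matrices and gap labels. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}.

\section{Skew-Shift Cocycles: Background}\label{s:prelim}

We write $\ee(t)=e^{2\pi it}$ and $\langle k\rangle=1+|k|$. Positive constants $C,c$ may change from line to line and may always depend on $\omega$.

\subsection{The Frequency}

Let $q_k$ be the continued fraction denominators of $\omega$. We call $q_k$ \emph{regular} if \eqref{eq:freq} holds. For large $\Theta$, the set of $\omega$ with $a_i\le\Theta i^2$ for all $i$ has positive measure. Ergodicity of the Gauss map therefore shows that almost every $\omega$ has infinitely many regular denominators.

Our assumption implies $a_i=O(i^2)$, and hence
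\begin{equation}\label{eq:dio}
\|j\omega\|\ge\frac{c}{j\log^2(2j)},\qquad j\ge1.
\end{equation}
If $q$ is a denominator, then $\|j\omega\|>1/(2q)$ for $0<j<q$. If $h$ has bounded variation on $\T$, the Denjoy--Koksma and Koksma inequalities give
\begin{equation}\label{eq:DK}
\Big|\sum_{j=0}^{N-1}h(y+j\omega)-N\!\int h\Big|\le
\begin{cases}\operatorname{Var}h&\text{if $N$ is a denominator},\\
C\sqrt N\operatorname{Var}h&\text{for all }N.\end{cases}
\end{equation}

\subsection{Transfer Matrices}

The energy and the sampling function enter only through $w=E-v$, and we shall need complex-valued $w$. Let $\A=\A(\rho,S)$ be the set of $\Z^2$-periodic functions that are holomorphic on $|\im x|,|\im y|<\rho$, continuous on the closure, and satisfy $\sup(1+|w|)<e^S$. It carries the uniform topology. For $w\in\A$ put
\[
A=\begin{bmatrix}w&-1\\1&0\end{bmatrix},\qquad
M_n=(A\circ T^{n-1})\cdots(A\circ T)A=
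\begin{bmatrix}D_n&-D_{n-1}\circ T\\D_{n-1}&-D_{n-2}\circ T\end{bmatrix}.
\]
When $w=E-v$, the entry $D_n(p)$ is the determinant of $E-H_p$ restricted to $[0,n)$. Since $\det M_{n+1}=1$,
\begin{equation}\label{eq:wronski}
(D_n\circ T)D_n-(D_{n-1}\circ T)D_{n+1}=1.
\end{equation}
Set $u_n=\frac1n\log\|M_n\|$ and
\[
U_n=\max_{\T^2}u_n,\qquad L_n=\int_{\T^2}u_n,\qquad
\Lambda_n=\inf_{y\in\T}\frac1n\int_\T\log|D_n(x,y)|\,dx.
\]
Then $\Lambda_n\le L_n\le U_n$. The exponent $L=L(w)=\lim L_n=\inf L_n$ is upper semicontinuous on $\A$, and $L_v(E)=L(E-v)$. From $\|A^{\pm1}\|\le e^S$ we get
\begin{equation}\label{eq:basic}
\begin{gathered}
|u_n\circ T-u_n|\le 2S/n,\qquad |NL_N-nL_n|\le S|N-n|,\\
U_{2n}\le U_n,\qquad U_N\le U_n+Sn/N.
\end{gathered}
\end{equation}
The rescaled function $(x,y)\mapsto u_n(x,y/n)$ is plurisubharmonic on the tube $\{z\in\C^2:|\im z|<\rho/2\}$, with values in $[0,S]$.

Let $w^{(n)}$ be the Fourier partial sum of $w$ of degree $\lceil Cn\rceil$ in each variable. If $C=C(\rho,S)$ is large, replacing $w$ by $w^{(n)}$ changes $M_1,\dots,M_n$ by at most $1/2$ in norm on $\T^2$. Their entries become trigonometric polynomials of degree $O(n^3)$. We call this \emph{truncation at scale $n$}.

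We use two standard tools. The first is the avalanche principle of Goldstein and Schlag \cite[Proposition~2.2]{GS01}, in the form that allows singular matrices; see \cite{GS08} and \cite[Section~2]{GSV}.

\begin{lemma}\label{l:AP}
Let $A_1,\dots,A_k$ be complex $2\times2$ matrices with $|\det A_j|\le1$ and $\|A_j\|\ge\mu>k$. Suppose that
$\log\|A_{j+1}\|+\log\|A_j\|-\log\|A_{j+1}A_j\|<\frac12\log\mu$ for $1\le j<k$. Then, with an absolute constant $C$,
\[
\Big|\log\|A_k\cdots A_1\|+\sum_{j=2}^{k-1}\log\|A_j\|-\sum_{j=1}^{k-1}\log\|A_{j+1}A_j\|\Big|\le\frac{Ck}\mu.
\]
\end{lemma}

The second is a consequence of Cartan's estimate. Part (b) is a version of the splitting lemma of \cite{BGS}. Put $r_0=\min(\rho,1)/100$.

\begin{lemma}\label{l:cartan}
Let $\ell\in\{1,2\}$. Let $g$ be plurisubharmonic and at most $S$ on $\{z\in\C^\ell:|\im z|<\rho/2\}$, with $g\le0$ on $\R^\ell$. The following hold for $t>0$, with constants depending only on $\rho$ and $S$.
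\begin{enumerate}
\item[{\rm(a)}] If a cube $Q\subset\R^\ell$ of side $r\le r_0$ contains a point $p$ with $g(p)\ge-a$, then $\mes\{z\in Q:g(z)<-t\}\le Cr^\ell e^{-ct/(a+r)}$.
\item[{\rm(b)}] If $\ell=1$, $g$ is $1$-periodic, and $\int_\T g\ge-\delta\ge-r_0^2$, then $\mes\{x\in\T:g(x)<-t\}\le Ce^{-ct/\sqrt\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a real unit vector $\xi$, the three lines theorem gives $g(p+\zeta\xi)\le2S|\im\zeta|/\rho$. Hence $h(\zeta)=g(p+2r\zeta\xi)/(a+40Sr/\rho)$ is subharmonic and at most $1$ on $|\zeta|<10$, and $h(0)\ge-1$. Cartan's estimate gives $\mes\{\zeta\in[-1,1]:h(\zeta)<-t\}\le Ce^{-ct}$. Integration in polar coordinates about $p$ proves (a). In (b), every interval of length $r=\sqrt\delta$ contains a point where $g\ge-2r$, so (a) applies.
\end{proof}

\subsection{Eigenvalue Counts in a Gap}

Call $w=E-v$ \emph{gapped} if $v$ is real and $E\in\R\setminus\Sigma_v$. By Johnson's theorem \cite{J}, the equation $H_p\varphi=E\varphi$ then has a nonzero real solution decaying at $+\infty$, unique up to a factor, and
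\[
s(p)=\varphi_0/\varphi_{-1}\in\R\cup\{\infty\}
\]
is continuous in $p$. It satisfies $s\circ T=w-1/s$. Define the \emph{counting cocycle} by $\nu(p)=1$ if $s(p)>0$ or $s(p)=\infty$, and $\nu(p)=0$ otherwise.

By Sturm oscillation theory, $\sum_{j<n}\nu(T^jp)$ differs by $O(1)$ from the number of eigenvalues below $E$ of $H_p$ restricted to $[0,n)$. Thus $\int\nu$ is the integrated density of states $\mathcal N_v(E)$. On distinct gaps, $\mathcal N_v$ takes distinct values in $(0,1)$; see \cite{DF}. We need the gap labeling theorem in the following form.

\begin{lemma}\label{l:label}
If $w=E-v$ is gapped, there are an integer $m=m(w)$ and a bounded measurable $\psi:\T^2\to\R$ such that $\mathcal N_v(E)\equiv m\omega\pmod1$ and
\begin{equation}\label{eq:cob}
\nu=\mathcal N_v(E)+\psi\circ T-\psi,\qquad \ee(\psi(x,y))=\ee(-my).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\frac1\pi\arctan s\in(-\frac12,\frac12]$ and $\Phi=\nu+\phi\circ T-\phi$. As a function of $s$ and $w$, the quantity $\Phi$ is continuous: the jump of $\nu$ at $s=0$ cancels that of $\phi\circ T$, and its jump at $s=\infty$ cancels that of $-\phi$.

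Let $(l,m)$ be the degree of the continuous map $\ee(\phi)$. Then $\ee(\Phi)$ has degree $(0,l)$, so $l=0$. Hence $\phi\equiv my+\theta\pmod1$ with $\theta:\T^2\to\R$ continuous. The continuous function $\Phi-\theta\circ T+\theta$ takes values in $m\omega+\Z$, so it is constant. Put $\psi=\theta-\phi$, and integrate to identify the constant.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

\subsection{Strategy}

By Lemma~\ref{l:label}, a gap is determined by its label $m$, so our task is to bound the labels. The one analytic input is that the determinants are rarely small on \emph{every} horizontal circle:
\begin{equation}\label{eq:W}
\sup_{y\in\T}\ \mes\{x\in\T:|D_n(x,y)|\le2\}\le C_0e^{-n^\tau},\qquad n\ge1.
\end{equation}
This fails for the almost Mathieu operator at energies in the spectrum, where $D_n$ depends only on $y$. The proof splits into two theorems.

\begin{theorem}\label{t:det}
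Let $v$ be as in Theorem~\ref{t:main}, let $L_v(E_0)>0$, and let $\rho>0$. There are $C_0,\tau>0$ such that \eqref{eq:W} holds for all $w$ in a neighborhood of $E_0-v$ in $\CC_\rho$.
\end{theorem}

\begin{theorem}\label{t:labels}
Let $\mathcal U\subset\CC_\rho$ be a bounded set on which \eqref{eq:W} holds with fixed $C_0,\tau>0$. Then $m(w)$ takes only finitely many values as $w$ ranges over the gapped elements of $\mathcal U$.
\end{theorem}

For Theorem~\ref{t:det}, we show that $U_n$ and $\Lambda_n$ both approach $L$ at a polynomial rate. As in \cite{BGS}, the tools are the avalanche principle and subharmonicity. The estimate for $\Lambda_n$ needs a starting point. We find one far from the real axis in $x$, as in \cite{He,SS}, and return to the real axis in finitely many steps.

For Theorem~\ref{t:labels}, we solve \eqref{eq:cob} for $\psi$ by the classical Fourier method for the skew-shift \cite{Ka}. This costs slightly more than one $y$-derivative in $L^1$. An indicator function has only one such derivative, but \eqref{eq:W} lets us gain a little more after integrating in $x$. It follows that the functions $\psi$, modulo constants, form a precompact family in $L^1$. Exponentiating the transfer function of an integer-valued cocycle is a classical device \cite{FKS}; here it turns precompactness into a bound on $m$.

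\subsection{Details: Lower Bounds for Determinants}

Fix $\rho,S,\gamma>0$ and put $\sigma=1/400$. In this subsection, unnumbered constants depend only on $\omega,\rho,S,\gamma$. The point of the first lemma is that its error depends only on the ratio of the two scales.

\begin{lemma}\label{l:equi}
If $w\in\A$, $q$ is a denominator, and $n\le q$, then $U_q\le L_n+C(n/q)^{1/30}$.
\end{lemma}

\begin{proof}
Put $\delta=(n/q)^{1/30}$; we may assume $\delta<\rho/8$. Convolve $u_n(x,y/n)$ in each complex variable with a smooth radial probability density supported in the disc of radius $\delta$, and undo the rescaling. This gives a smooth function $\tilde u\ge u_n$ on $\T^2$. The mean of $u_n(x,y/n)$ over real translates is a bounded convex function of $(\im x,\im y)$, so $\int\tilde u\le L_n+C\delta$. Moreover,
\[
\tilde u=\sum_k\ee(kx)h_k(y),\qquad
\|h_k\|_\infty+n^{-1}\|h_k'\|_\infty\le b_k:=C\delta^{-4}\langle k\rangle^{-3}.
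\]

Fix $p\in\T^2$, write $T^jp=(x_j,y_j)$, and let $z_j=\ee(kx_j)h_k(y_j)$ with $k\ne0$. For $l\ge1$,
\[
z_{j+l}\overline{z_j}=\ee\big(k\tbinom l2\omega\big)F_l(y_j),\qquad
F_l(y)=\ee(kly)h_k(y+l\omega)\overline{h_k(y)}.
\]
We have $\operatorname{Var}F_l\le Cb_k^2(|k|l+n)$, and integration by parts gives $|\int F_l|\le Cb_k^2\min(1,n/l)\le Cb_k^2\sqrt{n/l}$. Van der Corput's inequality with $H=\lceil n^{1/3}q^{2/3}\rceil$ shifts, together with \eqref{eq:DK}, yields
\[
\Big|\frac1q\sum_{j<q}z_j\Big|^2\le Cb_k^2\Big(\sqrt{\frac nH}+\frac{|k|H}q\Big)\le Cb_k^2|k|\,\delta^{10}.
\]
For $k=0$, \eqref{eq:DK} shows that the average of $h_0(y_j)$ is within $b_0n/q$ of $\int\tilde u$. Summing over $k$, we get $\frac1q\sum_{j<q}\tilde u(T^jp)\le L_n+C\delta$. Finally, cutting $M_q$ into blocks of length $n$ and averaging over the $n$ possible offsets gives $u_q\le\frac1q\sum_{j<q}u_n\circ T^j+2Sn/q$.
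\end{proof}

\begin{prop}\label{p:upper}
Let $w_0\in\A$ and $L(w_0)\ge3\gamma$. There are a constant $C_1$ and a neighborhood of $w_0$ in $\A$ on which
\begin{equation}\label{eq:upper}
L\ge\gamma,\qquad U_N\le L+C_1N^{-\sigma}\quad\text{for all }N\ge1.
\end{equation}
\end{prop}

\begin{proof}
Let $\e_0>0$ be small in terms of $\omega,\rho,S,\gamma$. Lemma~\ref{l:equi} shows that $U_{q_k}(w_0)\to L(w_0)$. So there is a regular denominator $q_*\ge1/\e_0$ such that
\[
U_{q_*}>2\gamma,\qquad U_{q_*}-L_{2q_*}<\e_0
\]
at $w_0$, and hence on a neighborhood of $w_0$. Fix $w$ in this neighborhood.
\medskip

\noindent\textbf{Claim.} Let $\e\le\e_0$, and let $q$ be a denominator with $q_*\le q\le\e^{-100}q_*$, $q\ge1/\e$, $U_q\ge\gamma$, and $U_q-L_{2q}\le\e$. Then there is a denominator $q'\in[\e^{-94}q,\frac12\e^{-100}q]$ with
\[
U_{q'}-L_{2q'}\le\e^2,\qquad L_{2q'}\ge U_q-3\e.
\]

We first deduce the proposition. Iterating the claim from $q^{(0)}=q_*$, with $\e_j=\e_0^{2^j}$, gives denominators $q^{(j)}\le\e_j^{-100}q_*$. The condition $U_{q^{(j)}}\ge\gamma$ persists because $3\sum\e_j\le\gamma$. Summing the losses gives $L\ge U_{q^{(j)}}-6\e_j$, and in particular $L\ge\gamma$. If $q^{(j+1)}\le N<q^{(j+2)}$, then $N\le\e_j^{-400}q_*$, and \eqref{eq:basic} gives
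\[
U_N\le U_{q^{(j)}}+S\e_j\le L+C(q_*/N)^{1/400}.
\]
The remaining values $N<q^{(1)}\le\e_0^{-100}q_*$ are absorbed into $C_1$.

\begin{proof}[Proof of Claim]
We begin with the estimate
\begin{equation}\label{eq:LDT}
\mes\{p\in\T^2:u_{2q}(p)<U_q-\gamma/20\}\le C\exp(-c\e^{-1/4}).
\end{equation}
Let $r=2\e^{1/4}$, and let $Q$ be a rectangle with $x$-side $r$ and $y$-side $r/(2q)$. The sets $T^jQ$, $0\le j\le rq$, have disjoint $y$-projections, so their union has measure at least $r^3/2$. By Markov's inequality, $\{u_{2q}<U_q-r\}$ has measure at most $\e/r<r^3/2$. Thus some $T^jQ$ contains a point where $u_{2q}\ge U_q-r$. By \eqref{eq:basic}, $Q$ contains a point where $u_{2q}\ge U_q-(1+S)r$. Applying Lemma~\ref{l:cartan}(a) to $u_{2q}(x,y/(2q))-U_q$ and summing over a cover of $\T^2$ by such rectangles proves \eqref{eq:LDT}.

Next let $\frac12\e^{-3}\le k\le\e^{-100}$. Suppose none of the points $T^{jq}p$, $0\le j<k$, lies in the set in \eqref{eq:LDT}. The matrices $A_j=M_q(T^{(j-1)q}p)$ then satisfy
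\[
\log\|A_j\|\le qU_q,\qquad\log\|A_{j+1}A_j\|\ge2qU_q-\gamma q/10.
\]
Hence Lemma~\ref{l:AP} applies with $\mu=e^{\gamma q/2}\ge e^{\gamma/(2\e)}>k$. Dividing its conclusion by $kq$ and integrating over $p$ gives
\[
|L_{kq}-L^*|\le C/k+Ck\exp(-c\e^{-1/4}),\qquad L^*:=2L_{2q}-L_q\ge U_q-2\e.
\]
Together with \eqref{eq:basic}, this shows that
\begin{equation}\label{eq:flat}
|L_N-L^*|\le C\e^3\quad\text{for }\e^{-3}q\le N\le\e^{-100}q.
\end{equation}

Let $q'$ be the first denominator that is at least $\e^{-94}q$. Denominators grow at least geometrically and $q\le\e^{-100}q_*$, so the indices of $q'$ and $q_*$ differ by at most $C\log(1/\e)$. By \eqref{eq:freq}, $q'\le C\log^2(1/\e)\,\e^{-94}q\le\frac12\e^{-100}q$. Lemma~\ref{l:equi} with $n=\lceil\e^{-3}q\rceil$ and \eqref{eq:flat} now give
\[
U_{q'}\le L_n+C\e^3\le L_{2q'}+C\e^3,\qquad L_{2q'}\ge U_q-2\e-C\e^3.
\]
The claim follows because $\e_0$ is small.
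\end{proof}
This completes the proof of Proposition~\ref{p:upper}.
\end{proof}

The next result says that a rough lower bound on $\Lambda_n$ improves itself. It is essential that $\kappa$ does not depend on $n_0$.

\begin{prop}\label{p:lower}
There is $\kappa=\kappa(\rho,S,\gamma)>0$ with the following property. Given $C_1$ and $n_0$, there are $C_2$ and $N_0$ such that, if $w\in\A$ satisfies \eqref{eq:upper} and $\Lambda_n\ge L-\kappa$ for $n_0\le n<N_0$, then
\[
\Lambda_N\ge L-C_2N^{-\sigma/20}\quad\text{for all }N\ge N_0.
\]
\end{prop}

\begin{proof}
We prove the bound for one $N\ge N_0$, assuming $\Lambda_n\ge L-\kappa$ for $n_0\le n<N$. The constant $C_2$ will not depend on $N_0$. For large $N_0$ the bound implies $\Lambda_N\ge L-\kappa$, so the proposition follows by induction.
\smallskip

\emph{Step 1: Notation.} Fix $y$, and let $R=6^{20/\sigma}$. Let $h$ be the largest integer with $N/R^h\ge N^{1/10}$, and put $n=\lfloor N/R^h\rfloor$. Thus $n$ is comparable to $N^{1/10}$. For large $N_0$ we have $n\ge n_0$ and $\bar L:=L+C_1n^{-\sigma}\le L+\kappa$.

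For $1\le i\le h$, the points $\lfloor aN/R^i\rfloor$, $a\in\Z$, cut $[0,N)$ into \emph{blocks of level $i$}. These partitions are nested. A \emph{pair} is the union of two adjacent blocks of the same level. For an interval $I=[a,b)\subset[0,N)$, let $M_I(x)=M_{b-a}(T^a(x,y))$. Following \cite{GS08}, we insert projections at the two ends: let $\tilde M_I$ be $M_I$ multiplied by $\operatorname{diag}(1,0)$ on the right if $a=0$, and on the left if $b=N$. For $|I|\ge n$ put
\[
g_I(x)=\bar L-|I|^{-1}\log\|\tilde M_I(x)\|\ge0,\qquad d_I=\int_\T g_I .
\]
The projections do not change the upper left entry, so $d_I\le2\kappa$ for every pair $I$. Since $\|\tilde M_{[0,N)}\|=|D_N|$, we must show that $d_{[0,N)}\le C_2N^{-\sigma/20}$.
\smallskip

\emph{Step 2: From one level to the next.} Let $J$ be a pair of level $i-1$, or let $J=[0,N)$ if $i=1$. It consists of at most $2R$ blocks of level $i$, of lengths $b$ or $b+1$ with $b\ge n$. We show that
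\begin{equation}\label{eq:step}
|J|d_J\le3\sum_I|I|d_I+1,
\end{equation}
where $I$ runs over the pairs of level $i$ contained in $J$.

Let $\mathcal B$ be the set of $x$ at which $g_I>\gamma/20$ for some such $I$. By Lemma~\ref{l:cartan}(b), $\mes\mathcal B\le C\sum_Ie^{-c/\sqrt{d_I}}$, and this is less than $r_0$ if $\kappa$ is small. For $x\notin\mathcal B$, the matrices $\tilde M$ of the blocks satisfy the hypotheses of Lemma~\ref{l:AP} with $\mu=e^{\gamma b/2}$, because $\bar L\ge\gamma$ and $\gamma|I|/20<\gamma b/4$. For large $N_0$ the error in that lemma is at most $1$. Since $g\ge0$ for the single blocks, we obtain
\[
|J|g_J(x)\le\sum_I|I|g_I(x)+1,\qquad x\notin\mathcal B.
\]
In particular, every interval of length $r_0$ contains a point where $g_J\le C$. By Lemma~\ref{l:cartan}(a), $\|g_J\|_{L^2}\le C$. Therefore
\[
\int_{\mathcal B}g_J\le C\sum_Ie^{-c/(2\sqrt{d_I})}\le\frac1R\sum_Id_I,
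\]
provided that $\kappa$ is small in terms of $\rho,S,\gamma$. This fixes $\kappa$. As $|J|\le2R|I|$, \eqref{eq:step} follows.

Let $X_i$ be the sum of $|I|d_I+1$ over all pairs of level $i$. Each pair lies in at most two pairs of the previous level. Hence $X_{i-1}\le6X_i$, and
\begin{equation}\label{eq:growth}
Nd_{[0,N)}\le3X_1\le6^hX_h\le N^{\sigma/20}X_h.
\end{equation}

\emph{Step 3: The finest level.} In this step constants may also depend on $C_1$. Put $f(y')=\bar L-\int_\T u_{4n}(x,y')\,dx\ge0$, so that $\int f\le C_1n^{-\sigma}$. Let $I=[a,b)$ be a pair of level $h$, other than the first or the last. For $a-n<j\le a$ we have $I\subset[j,j+4n)$. Applying \eqref{eq:upper} to the two complementary intervals gives
\[
|I|d_I\le4nf(y+j\omega)+Cn^{1-\sigma}.
\]
Average over $j$ and sum over $I$. The ranges of $j$ are disjoint, and the two end pairs contribute $O(n)$. Thus
\[
X_h\le4\sum_{j=0}^{N-1}f(y+j\omega)+CNn^{-\sigma}+Cn.
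\]
After truncating at scale $4n$ and passing to the Hilbert--Schmidt norm, we see that $u_{4n}$ is within $C/n$ of $\frac1{8n}\log P$, where $P$ is a positive trigonometric polynomial of degree $O(n^3)$. This bounded function has $O(n^3)$ intervals of monotonicity in $y$. So $f$ is within $C/n$ of a function of variation $O(n^3)$. By \eqref{eq:DK},
\[
X_h\le CNn^{-\sigma}+Cn^3\sqrt N\le CN^{1-\sigma/10}.
\]
Combining this with \eqref{eq:growth} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:det}]
Let $w_t(x,y)=E_0-v(x+it,y)$ and $\gamma=L(w_0)/3$. Since $c_d$ has no real zero, there is $t_1>0$ with $|w_{t_1}|\ge3$ on $\T^2$. Choose $S$ so that $w_t\in\A(1,S)$ for $|t|\le t_1+1$, and let $\kappa=\kappa(1,S,\gamma)$. The transfer matrices of $w_t$ are those of $w_0$ evaluated at $(x+it,y)$. Hence $L(w_t)$ is convex in $t$, and it is even because $w_0$ is real. It is therefore nondecreasing and at least $3\gamma$ for $t\ge0$.

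Call $t$ \emph{good} if $\Lambda_n(w_t)\to L(w_t)$. We first check that $t_1$ is good. For $w=w_{t_1}$, the ratios $r_n=D_{n+1}/D_n$ satisfy $r_n=w\circ T^n-1/r_{n-1}$. Thus $|r_n|\ge2$, and $r_n=r\circ T^n+O(4^{-n})$, where the continuous function $r$ is the corresponding infinite continued fraction. By unique ergodicity of $T$, the functions $\frac1n\log|D_n|$ converge uniformly to a constant. The same recursion run from the other end gives $|D_{n-1}\circ T|\le|D_n|/2$. Hence $|D_n|\le\|M_n\|\le2|D_n|$, and the constant is $L(w_{t_1})$.

Suppose that $t\le t_1$ is good, and let $0\le t'<t$ with $t-t'\le\kappa/(2S)$. For each $y$, the quantity $\frac1n\int\log|D_n|\,dx$ is a convex function of the height. For large $n$ it is nonnegative at height $t$ and at most $S$ at height $t+1$, so its slopes to the left of $t$ are at most $S$. Consequently, for all large $n$,
\[
\Lambda_n(w_{t'})\ge\Lambda_n(w_t)-\kappa/2\ge L(w_t)-\kappa\ge L(w_{t'})-\kappa.
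\]
Propositions~\ref{p:upper} and~\ref{p:lower} show that $t'$ is good. After finitely many steps we conclude that $0$ is good.

Now take the given $\rho$, choose $S'$ with $w_0\in\A(\rho,S')$, and let $\kappa'=\kappa(\rho,S',\gamma)$. Take $C_1$ from Proposition~\ref{p:upper}. Choose $n_0$ with $\Lambda_n(w_0)\ge L(w_0)-\kappa'/2$ for $n\ge n_0$, and take $N_0$ from Proposition~\ref{p:lower}. The integral $\int\log|D_n(x,y)|\,dx$ is jointly continuous in $(w,y)$ wherever the analytic function $D_n(\cdot,y)$ is not identically zero. Also, $L$ is upper semicontinuous. Hence the finitely many inequalities $\Lambda_n\ge L-\kappa'$, $n_0\le n<N_0$, hold on a neighborhood of $w_0$.

On a neighborhood of $w_0$ we therefore have $U_N\ge\gamma$ and $U_N-\Lambda_N\le(C_1+C_2)N^{-\sigma/20}$ for $N\ge N_0$. Apply Lemma~\ref{l:cartan}(b) to $\frac1N\log|D_N(\cdot,y)|-U_N$ with $t=\gamma/2$. This gives \eqref{eq:W} with $\tau=\sigma/50$ and a suitable $C_0$.
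\end{proof}

\subsection{Details: Boundedness of the Labels}

Fix a smooth even function $\eta$, supported in $\frac12<|\xi|<2$, with $\sum_{i\ge0}\eta(2^{-i}\xi)=1$ for $|\xi|\ge1$. Write $\hat g(k,j)$ for the coefficient of $\ee(kx+jy)$ in $g$. For $K,J\in\{1,2,4,\dots\}$, let $P_K$ and $Q_J$ be the Fourier multipliers $\eta(k/K)$ and $\eta(j/J)$. Let $P_0$ be integration in $x$. These operators are uniformly bounded on $L^1$. Sums over $K$ include $K=0$.

For $B\ge2$, call a real trigonometric polynomial $F$ \emph{$B$-tame} if it has degree at most $B$ in each variable, $|F|\le e^B$ on $\T^2$, and $\max_x|F(x,y)|\ge1$ for every $y$.

\begin{lemma}\label{l:cells}
If $F$ is $B$-tame, there is a nonempty set $Y\subset\T$ of at most $CB^2$ points with the following property. Over each component of $\T\setminus Y$, the zero set of $F$ consists of at most $2B$ disjoint analytic graphs $x=\xi(y)\in[0,1)$, and both $\xi$ and $\xi'$ are monotone.
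\end{lemma}

\begin{proof}
Up to a monomial, $F$ is a polynomial in $\ee(x)$ and $\ee(y)$ of total degree at most $4B$. Let $G$ be an irreducible factor that has a zero on $\T^2$. It does not divide $G_x$, since $F$ vanishes on no horizontal circle. Consider the other irreducible factors, together with
\[
\ee(x)-1,\qquad G_x,\qquad G_y,\qquad G_{xx}G_y^2-2G_{xy}G_xG_y+G_{yy}G_x^2 .
\]
For each of these polynomials that $G$ does not divide, put into $Y$ the $y$-coordinates of its common zeros with $G$ on $\T^2$. Also put $0$ into $Y$. By B\'ezout's theorem, $\#Y\le CB^2$.

Near a real zero with $y\notin Y$, the complex zero set of $F$ is a single analytic graph $x=\xi(y)$. It is real because $F$ is real. By compactness, these graphs continue over the whole component. Each of $\ee(\xi)-1$, $\xi'$, and $\xi''$ vanishes either identically or nowhere on it.
\end{proof}

The following lemma supplies the gain beyond one derivative.

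\begin{lemma}\label{l:gain}
Let $F,G$ be $B$-tame, and let $g=\one_{\{F>0\}}-\one_{\{G>0\}}$. Suppose that $\int_\T|g(x,y)|\,dx\le\beta\le1$ for every $y$. Then, with an absolute constant $C$,
\[
\Big(1+\frac J{\langle K\rangle}\Big)\|P_KQ_Jg\|_1\le CB^2\beta^{1/16}\langle K\rangle^{-1/4}J^{-1/(32B)}.
\]
\end{lemma}

\begin{proof}
Denote the left side by $W$. The function $g$ has variation $O(B)$ on every horizontal and every vertical circle. Thus $\|P_KQ_Jg\|_1\le CB\min(\langle K\rangle^{-1},J^{-1})$, and
\begin{equation}\label{eq:W1}
W\le CB\langle K\rangle^{-1}.
\end{equation}

If $|y-y'|\le\delta$, then $|F(x,y)-F(x,y')|\le2\pi Be^B\delta$ by Bernstein's inequality. The Remez inequality for trigonometric polynomials and tameness give $\mes\{x:|F(x,y)|\le t\}\le Ct^{1/(2B)}$. The same holds for $G$. Therefore
\begin{equation}\label{eq:mod}
\int_\T|g(x,y)-g(x,y')|\,dx\le\mu(\delta):=\min\big(2\beta,\,C\delta^{1/(2B)}\big).
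\end{equation}

We use this to estimate the second difference $\Delta_\delta^2h(y)=h(y+\delta)-2h(y)+h(y-\delta)$ of $h(y)=\int_\T g(x,y)\ee(-kx)\,dx$. Let $Y$ be the union of the sets that Lemma~\ref{l:cells} provides for $F$ and $G$. On a component of $\T\setminus Y$, the function $h$ is a constant plus at most $4B$ terms of the form $\pm\int_0^{\xi(y)}\ee(-kx)\,dx$. Since $\xi$ and $\xi'$ are monotone and $0\le\xi<1$, we have $|\xi'|\le1/r$ at distance at least $r$ from $Y$. Over that part of the component, the integrals of $|\xi''|$ and of $|\xi'|^2$ are both at most $1/r$. Summing over the graphs and the components,
\[
\int_{\operatorname{dist}(y,Y)\ge r}|h''|\,dy\le CB^3\langle k\rangle/r .
\]
For $r\ge\delta$, use this bound where $\operatorname{dist}(y,Y)\ge2r$, and use \eqref{eq:mod} elsewhere. This gives
\[
\|\Delta_\delta^2h\|_1\le CB^3\langle k\rangle\delta^2/r+CB^2r\mu(\delta).
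\]
With $r=2\delta/\sqrt{\mu(\delta)}$, the right side is at most $CB^3\langle k\rangle\delta\sqrt{\mu(\delta)}$.

The operator $Q_J$ annihilates trigonometric polynomials of degree at most $J/2$. So Jackson's inequality gives $\|Q_Jh\|_1\le C\sup_{\delta\le1/J}\|\Delta^2_\delta h\|_1$. Summing over $|k|\le2K$, we get
\begin{equation}\label{eq:W2}
W\le CB^3\langle K\rangle^2\sqrt{\mu(1/J)}\le CB^3\langle K\rangle^2\beta^{1/4}J^{-1/(8B)}.
\end{equation}
The lemma follows by multiplying the $3/4$ power of \eqref{eq:W1} by the $1/4$ power of \eqref{eq:W2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:labels}]
Let $w\in\mathcal U$ be gapped, and let $\nu,\psi,m$ be as in Lemma~\ref{l:label}. All constants below are independent of $w$.
\smallskip

\emph{Step 1: Approximating $\nu$.} Let $F_n$ be the function $D_n\cdot(D_{n-1}\circ T)$ after truncation at scale $n$, and put $\nu_n=\one_{\{F_n>0\}}$. Wherever $|D_n|$ and $|D_{n-1}\circ T|$ both exceed $2$, we have $|F_n|\ge1$, and $F_n$ has the sign of $s_n:=(D_{n-1}\circ T)/D_n$. The map $T$ sends horizontal circles isometrically to horizontal circles. Hence \eqref{eq:W} shows that $F_n$ is $B_n$-tame for $n\ge n_1$, where $B_n=Cn^3$ and $n_1$ is independent of $w$.

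Suppose all four determinants in \eqref{eq:wronski} exceed $2$ in modulus. The two products there differ by $1$, so they have the same sign. Then $s_ns_{n+1}>0$, and $\nu_{n+1}=\nu_n$. By \eqref{eq:W},
\[
\sup_y\int_\T|\nu_{n+1}-\nu_n|\,dx\le Ce^{-n^\tau}.
\]

We claim that $\nu_n\to\nu$ almost everywhere. By Borel--Cantelli, for almost every $p$ both $|D_n(p)|$ and $|D_n(Tp)|$ exceed $2$ for all large $n$. The decaying solution satisfies
\[
\varphi_n=D_n(p)\varphi_0-D_{n-1}(Tp)\varphi_{-1}\longrightarrow0.
\]
For such $p$, it follows that $\varphi_0$ and $\varphi_{-1}$ are both nonzero and that $s_n(p)\to s(p)$. This proves the claim.

Thus $\nu=\sum_{n\ge n_1}g_n$ in $L^1$, where $g_{n_1}=\nu_{n_1}$ and $g_n=\nu_n-\nu_{n-1}$ for $n>n_1$. Put $g_{n,K,J}=P_KQ_Jg_n$. Lemma~\ref{l:gain}, with $G=-1$ when $n=n_1$, gives
\begin{equation}\label{eq:major}
\log(2+K)\log^2(2J)\Big(1+\frac J{\langle K\rangle}\Big)\|g_{n,K,J}\|_1\le b_{n,K,J},
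\end{equation}
where
\[
b_{n,K,J}=CB_n^2e^{-n^\tau/16}\langle K\rangle^{-1/5}\log^2(2J)\,J^{-1/(32B_n)}.
\]
Since $K$ and $J$ are dyadic, $\sum_{n,K,J}b_{n,K,J}\le C\sum_nB_n^5e^{-n^\tau/16}<\infty$.
\smallskip

\emph{Step 2: Solving for $\psi$.} Let $\Pi_+$ be the Fourier projection onto $\{k\ne0,\ j/k\ge0\}$, and $\Pi_-$ the projection onto $\{k\ne0,\ j/k<0\}$. Composition with $T$ sends $\ee(kx+jy)$ to $\ee(j\omega)\ee(kx+(j+k)y)$, so it increases $j/k$ by one. For a trigonometric polynomial $g$, define
\[
\mathcal Rg=\sum_{j\ne0}\frac{\hat g(0,j)}{\ee(j\omega)-1}\ee(jy)
+\sum_{l\ge1}\Pi_+(g\circ T^{-l})-\sum_{l\ge0}\Pi_-(g\circ T^l).
\]
All three sums are finite. We show that
\begin{equation}\label{eq:Rbound}
\|\mathcal Rg_{n,K,J}\|_1\le Cb_{n,K,J}.
\end{equation}

If $K\ge1$, only the terms with $l\le4J/K$ contribute, and their frequencies satisfy $|k|\le2K$ and $|j|\le10J$. On such polynomials, each of $\Pi_\pm$ is a sum of two projections onto rectangles. By the $L^1$ bound for the Dirichlet kernel, its norm is at most $C\log(2+K)\log(2J)$.

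If $K=0$, then $\mathcal R$ acts by convolution in $y$ with $\sum_{0<|j|\le2J}\ee(jy)/(\ee(j\omega)-1)$. By \eqref{eq:dio}, the points $j\omega$ with $|j|\le2J$ are separated by $c/(J\log^2(2J))$. So this kernel has $L^2$ norm, and hence $L^1$ norm, at most $CJ\log^2(2J)$. In both cases \eqref{eq:Rbound} follows from \eqref{eq:major}.

We now verify that
\begin{equation}\label{eq:series}
\psi-\int\psi=\sum_{n,K,J}\mathcal Rg_{n,K,J}\quad\text{in }L^1(\T^2).
\end{equation}
The series converges by \eqref{eq:Rbound}, so it is enough to compare Fourier coefficients. For $k=0$ they agree by \eqref{eq:cob}. For $k\ne0$, iterate \eqref{eq:cob} to get, up to additive constants,
\[
\psi=\sum_{l=1}^{N}\nu\circ T^{-l}+\psi\circ T^{-N},\qquad
\psi=-\sum_{l=0}^{N-1}\nu\circ T^{l}+\psi\circ T^{N}.
\]
The $(k,j)$ coefficients of $\psi\circ T^{\pm N}$ tend to zero by the Riemann--Lebesgue lemma. Use the first identity when $j/k\ge0$, and the second when $j/k<0$. The resulting series involve only coefficients $\hat\nu(k,j')$ with $j'\ne0$, and for those we have $\hat\nu=\sum\hat g_{n,K,J}$. The order of summation may be changed, because
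\[
\sum_{l\in\Z}|\hat g_{n,K,J}(k,j+lk)|\le C\Big(1+\frac J{\langle K\rangle}\Big)\|g_{n,K,J}\|_1\le Cb_{n,K,J}.
\]
This proves \eqref{eq:series}.
\smallskip

\emph{Step 3: Compactness.} Each term of \eqref{eq:series} lies in a finite-dimensional space that depends only on $K$ and $J$. The terms also have a summable majorant that is independent of $w$. Hence the functions $\psi-\int\psi$, for gapped $w\in\mathcal U$, form a precompact subset of $L^1(\T^2)$. Since $\ee$ is Lipschitz on $\R$, so do the functions
\[
\ee\Big(\psi-\int\psi\Big)=z_w\,\ee(-m(w)y),\qquad|z_w|=1.
\]
Two such functions with different values of $m$ are at distance at least $1$ in $L^1$, as one sees from their Fourier coefficients. So only finitely many values of $m$ occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $\rho>0$. By Theorem~\ref{t:det} and compactness of $I$, there is a bounded neighborhood $\mathcal V$ of $v$ in $\CC_\rho$ such that \eqref{eq:W} holds, with fixed constants, on $\{E-v':E\in I,\ v'\in\mathcal V\}$. By Theorem~\ref{t:labels}, the gapped elements of this set have labels in one finite set of integers. For each $v'$, distinct gaps have distinct labels by Lemma~\ref{l:label}. This proves (2), and (1) is a special case.
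\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} A. Avila, J. Bochi, D. Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts, \emph{Duke Math. J.} \textbf{146} (2009), 253--280.

\bibitem{AJ} A. Avila, S. Jitomirskaya, The Ten Martini Problem, \emph{Ann. of Math.} \textbf{170} (2009), 303--342.

\bibitem{AK} A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \emph{Ann. of Math.} \textbf{164} (2006), 911--940.

\bibitem{B} J. Bourgain, \emph{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications}, Ann. of Math. Studies 158, Princeton University Press, 2005.

\bibitem{BGS} J. Bourgain, M. Goldstein, W. Schlag, Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift, \emph{Comm. Math. Phys.} \textbf{220} (2001), 583--621.

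\bibitem{BC} E. Bourgain-Chang, Spectral aspects of the skew-shift operator: a numerical perspective, \emph{Commun. Comput. Phys.} \textbf{15} (2014), 712--732.

\bibitem{D} D. Damanik, Schr\"odinger operators with dynamically defined potentials, \emph{Ergodic Theory Dynam. Systems} \textbf{37} (2017), 1681--1764.

\bibitem{DF} D. Damanik, J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Grad. Stud. Math. 221, Amer. Math. Soc., 2022.

\bibitem{DF2} D. Damanik, J. Fillman, The almost sure essential spectrum of the doubling map model is connected, arXiv:2204.03543.

\bibitem{FKS} H. Furstenberg, H. Keynes, L. Shapiro, Prime flows in topological dynamics, \emph{Israel J. Math.} \textbf{14} (1973), 26--38.

\bibitem{GJY} L. Ge, S. Jitomirskaya, J. You, The supercritical ten martini problem, arXiv:2611.13068.

\bibitem{GS01} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} \textbf{154} (2001), 155--203.

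\bibitem{GS08} M. Goldstein, W. Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, \emph{Geom. Funct. Anal.} \textbf{18} (2008), 755--869.

\bibitem{GSV} M. Goldstein, W. Schlag, M. Voda, On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling, \emph{Invent. Math.} \textbf{217} (2019), 603--701.

\bibitem{HLS} R. Han, M. Lemm, W. Schlag, Weyl sums and the Lyapunov exponent for the skew-shift Schr\"odinger cocycle, arXiv:1807.00233.

\bibitem{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} \textbf{58} (1983), 453--502.

\bibitem{J} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, \emph{J. Differential Equations} \textbf{61} (1986), 54--78.

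\bibitem{Ka} A. Katok, \emph{Combinatorial Constructions in Ergodic Theory and Dynamics}, Univ. Lecture Ser. 30, Amer. Math. Soc., 2003.

\bibitem{Kr} H. Kr\"uger, The spectrum of skew-shift Schr\"odinger operators contains intervals, \emph{J. Funct. Anal.} \textbf{262} (2012), 773--810.

\bibitem{SS} E. Sorets, T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, \emph{Comm. Math. Phys.} \textbf{142} (1991), 543--566.

\bibitem{Tao} K. Tao, Non-perturbative positive Lyapunov exponent of Schr\"odinger equations and its applications to the skew-shift, arXiv:1712.07900.

\end{thebibliography}

\end{document}
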